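\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\frg}{{\mathfrak g}}
\newcommand{\frn}{{\mathfrak n}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Pow}{Pow}
\DeclareMathOperator{\Char}{char}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
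\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Remarks}[Theorem]{Remarks}

\numberwithin{equation}{section}

\begin{document}

\title{The almost simple image problem in bounded rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no algorithm decides whether a finitely presented group maps onto an almost simple group with socle $\PSL_2(q)$ for some $q$. The same holds with $\PSL_2$ replaced by any Lie type other than those of Suzuki and Ree, or by all types up to a given rank, although such algorithms exist for simple images of a fixed untwisted type. The proof shows that Hilbert's tenth problem, which is decidable for finite fields with one automorphism, is undecidable for finite fields with two.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
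\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $\Gamma$ be a group given by a finite presentation and let $\calC$ be a class of finite groups that can be listed effectively. If $\Gamma$ maps onto a member of $\calC$, then trying the members in turn will eventually produce a surjection. If it does not, this procedure never stops. The \defi{image problem} for $\calC$ asks for an algorithm that tells the two cases apart.

For large classes there is no such algorithm. Slobodskoi \cite{Slo81} proved that the universal theory of finite groups is undecidable, and Bridson and Wilton \cite{BW15} proved that one cannot decide whether $\Gamma$ has a nontrivial finite quotient. Bridson, Evans, Liebeck and Segal \cite{BELS19} obtained the same conclusion for classes of simple groups containing infinitely many alternating groups, or classical groups of unbounded dimension. In bounded rank the known results go the other way. The $L_2$-quotient algorithm of Plesken and Fabia\'nska \cite{PF09}, extended by Jambor \cite{Jam15}, finds the images $\PSL_2(q)$ and $\PGL_2(q)$ for all $q$ at once. For any fixed untwisted Lie type, an algorithm in \cite{BELS19} decides whether $\Gamma$ has infinitely many simple images of that type, and finds them if it does not.

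These results leave out most of the \defi{almost simple} groups, that is, the groups lying between a nonabelian finite simple group $S$ (the socle) and $\Aut(S)$. The difficulty comes from field automorphisms, whose orders are unbounded. To our knowledge the image problem for almost simple groups with socle of a given Lie type has been open for every type, including $\PSL_2$.

In this paper we show that this problem is undecidable for every Lie type except possibly the three Suzuki and Ree types. It is also undecidable for the almost simple groups of Lie type and rank at most $r$, for each $r\ge 1$ (Theorem~\ref{thm:images}). The groups $\Gamma$ that we construct have abelianization $\Z^2$, and each has either no image of the required kind or infinitely many. We also find that the universal theory of each of these classes is undecidable (Theorem~\ref{thm:universal}).

Behind this lies a question about finite fields. The positive result of \cite{BELS19} uses the decidability of the theory of finite fields, due to Ax \cite{Ax68}. A homomorphism to $\Aut(S)$ is described instead by polynomial equations involving unknown automorphisms of the field. With one automorphism, solvability is still decidable, by a theorem of Hrushovski \cite{Hru04} (Proposition~\ref{prop:one}). We prove that with two it is undecidable, in every fixed characteristic (Theorem~\ref{thm:two}). So is the solvability, for some $q$ and $n$, of equations over $\F_{q^n}$ involving the map $x\mapsto x^q$ and the trace to $\F_q$ (Theorem~\ref{thm:trace}). The closest earlier results that we know are those of Zou and of Pogudin, Scanlon and Wibmer. Zou \cite{Zou21} showed that certain ultraproducts of finite fields with an automorphism have undecidable first-order theory, which does not decide the matter for existential sentences. In \cite{PSW20} equations with two commuting shifts are shown to be undecidable in rings of sequences, by a reduction from tiling that needs zero divisors.

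Pheidas \cite{Phe91} used powers of Frobenius to encode integers in $\F_q(t)$, where the order of vanishing at $t=0$ gives a notion of size. In a finite field every nonzero element is torsion, so exponents are at first sight only residue classes, and polynomial equations among them are only congruences. The main point of our proof is to recover a notion of size. If $z$ is a Kummer generator of an extension of degree $m$, then one trace condition singles out $1,z,\dots,z^{m-1}$ among all eigenvectors of the Galois group (Lemma~\ref{lem:interval}). This lets us compute modulo $m^2$ with exponents known to lie in $[0,m)$, and congruences then become equalities. We pass from fields to groups by letting a torus act on a root subgroup, a device that goes back to Mal'cev \cite{Mal61}.

\subsection*{Notation}
We write $\N=\{0,1,2,\dots\}$. The letter $p$ denotes a prime, $k$ is an algebraic closure of $\F_p$, and $E$ is a finite field. The fixed field of an automorphism $\sigma$ of $E$ is $E^\sigma$.

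A \defi{Lie type} is one of the symbols $A_n$, ${}^2A_n$, $B_n,\dots,{}^3D_4,\dots$ labelling the families of finite simple groups of Lie type, with the subscript specified. There are finitely many types of each rank. We call ${}^2B_2$, ${}^2G_2$ and ${}^2F_4$ the \defi{Suzuki--Ree types}. They occur only in characteristics $2$ and $3$. The \defi{dimension} of a type is that of the underlying simple algebraic group.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Equations over the integers and over fields with automorphisms}

A \defi{Diophantine system} is a finite set of equations of the forms
\[
  n_i=1,\qquad n_i+n_j=n_l,\qquad n_in_j=n_l
\]
in unknowns $n_1,\dots,n_s\in\N$. Any polynomial equation can be put in this shape by adding unknowns. By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat70}, no algorithm decides whether a Diophantine system is solvable.

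A \defi{system with $r$ automorphisms} is a finite set of polynomial equations, with integer coefficients, in variables $x_i$ and symbols $\sigma_1(x_i),\dots,\sigma_r(x_i)$. A \defi{solution} in a field consists of $r$ automorphisms of the field and values of the $x_i$ satisfying the equations. We allow conditions $f\ne0$, since these can be written as $fy=1$ with a new variable $y$.

\begin{Proposition}\label{prop:one}
It is decidable whether a system with one automorphism has a solution in some finite field, and whether it has a solution in some finite field of characteristic $p$.
\end{Proposition}

\begin{proof}
The second problem reduces to the first by adding the equation $p=0$. The theory of fields with an automorphism has a decidable model companion, ACFA \cite{Mac97,CH99}. By \cite{Hru04}, the consequences of ACFA are exactly the sentences that hold in $(\overline{\F}_q,\,x\mapsto x^q)$ for all but finitely many prime powers $q$. If the system has a solution in a finite field, then it has one in a model of ACFA. Conversely, if it has a solution in a model of ACFA, then it has one in $(\overline{\F}_q,\,x\mapsto x^q)$ for some $q$. The values of the variables then generate a finite field stable under the automorphism. So it suffices to test whether solvability of the system is consistent with ACFA.
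\end{proof}

The following normal form is suited to the construction of Section~\ref{sec:groups}.

\begin{Lemma}\label{lem:normal}
By adding variables, any system with automorphisms can be effectively rewritten as a list of conditions of the forms
\begin{equation}\label{eq:normal}
  x=1,\qquad x+y=z,\qquad \sigma_i(x)=y,\qquad \text{``$x$ is a nonzero square and $xy=z$''}.
\end{equation}
In any field of characteristic at least $7$, the solutions of the original system are exactly the restrictions of solutions of the new one.
\end{Lemma}

\begin{proof}
Naming intermediate results reduces us to the first three forms together with unrestricted products $xy=z$. Given $x$, choose $b\neq0$ with $b^2\ne\pm x$, which excludes at most five values. Then
\[
  x=\Bigl(\frac{b+x/b}{2}\Bigr)^2-\Bigl(\frac{b-x/b}{2}\Bigr)^2
\]
is a difference of nonzero squares. So $xy=z$ may be replaced by $x+x_2=x_1$, $x_1y=z_1$, $x_2y=z_2$ and $z+z_2=z_1$, with $x_1$ and $x_2$ nonzero squares.
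\end{proof}

\subsection{Groups of Lie type in large characteristic}\label{subsec:lie}

Fix an integer $d$, and assume throughout this subsection that $p$ is large enough in terms of $d$. Let $\bG$ be an adjoint, absolutely simple algebraic group of dimension at most $d$ over a finite field of characteristic $p$. Write $\widetilde{\bG}$ for its simply connected cover and $\frg$ for their common Lie algebra. Choose opposite Borel subgroups over the ground field, with common torus $T$ and unipotent radicals $U^\pm$, and let $\frn^\pm$ be the Lie algebras of $U^\pm$. For a finite extension $E$ of the ground field, let $\bG(E)^+$ be the subgroup generated by $U^+(E)$ and $U^-(E)$. We use the following known facts.

\begin{enumerate}
\item[(G1)] The Lie algebra $\frg_k$ is simple and generated by $\frn^\pm$, and its derivations are inner. The adjoint representation identifies $\bG$ with the identity component of $\Aut(\frg)$. The centralizer of $\frn^+$ in $\frg$ is the highest root space. The maps $y\mapsto\exp(\ad y)$ are $T$-equivariant isomorphisms of varieties $\frn^\pm\to U^\pm$. See \cite{Ste61,Sel67}.

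\item[(G2)] The group $\bG(E)^+$ is simple. It is the image of $\widetilde{\bG}(E)$ and the derived group of $\bG(E)$, in which its index is prime to $p$. Every simple group of Lie type in characteristic $p$, whose type has dimension at most $d$, arises in this way. If $\bG$ is defined over $\F_p$, then
\[
  \Aut\bigl(\bG(E)^+\bigr)=\Aut(\frg_E)\rtimes\Gal(E/\F_p).
\]
See \cite[Sections 2.2 and 2.5]{GLS98}.

\item[(G3)] If $\bG$ is defined over $\F_p$, then a representation of $\bG(\F_p)^+$ over $k$ of degree at most $d$ is completely reducible \cite{Gur99}. Every simple $k\widetilde{\bG}(\F_p)$-module is the restriction of a simple $\widetilde{\bG}_k$-module whose highest weight $\sum\lambda_i\omega_i$ satisfies $0\le\lambda_i<p$, where the $\omega_i$ are the fundamental weights \cite{Ste63}.

\item[(G4)] If $\bG$ is defined over $\F_p$ and $\bG(\F_p)^+\subset L\subset\bG(E)$ is a subgroup, then there is a subfield $E_1\subset E$ with $\bG(E_1)^+\subset L\subset\bG(E_1)$ \cite{BGL77}.
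\end{enumerate}

From now on $\bG$ is defined over $\F_p$ and $H:=\bG(\F_p)^+$. The highest root is Galois invariant, so it gives a homomorphism $\iota\colon\SL_2\to\bG$ over $\F_p$ with central kernel. Put
\begin{equation}\label{eq:utw}
  u(x)=\iota\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
  t=\iota\begin{pmatrix}2&0\\0&1/2\end{pmatrix},\qquad
  w=\iota\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\end{equation}
Then $u(1),t,w\in H$, and $u(x)=\exp(x\ad y_0)$ for a generator $y_0\in\frg$ of the highest root space.

\begin{Lemma}\label{lem:centralizers}
Let $E$ be a finite extension of $\F_p$.
\begin{enumerate}
\item The centralizer of $H$ in $\Aut(\frg_E)\rtimes\Gal(E/\F_p)$ is $\Gal(E/\F_p)$.
\item If $a\in\Aut(\frg_E)$ commutes with $U^+(\F_p)$ and $a^p=1$, then $a=u(x)$ for some $x\in E$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The group $\Gal(E/\F_p)$ centralizes $H$. An element of $\Aut(\frg_E)$ that centralizes $H$ commutes with $\exp(\ad y)$, and so with $\ad y$, for every $y\in\frn^\pm(\F_p)$. It therefore fixes these $y$, which generate $\frg_E$. This proves (1).

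In (2) we have $(a-1)^d=0$, so $\delta=\log a$ is defined and $a^j=\exp(j\delta)$ for $j\in\Z$. For $y,y'\in\frg_E$, the two sides of
\[
  \exp(j\delta)[y,y']=[\exp(j\delta)y,\exp(j\delta)y']
\]
are polynomials in $j$ of degree less than $2d<p$ which agree on $\F_p$. Comparing linear terms shows that $\delta$ is a derivation, so $\delta=\ad y_1$ with $y_1\in\frg_E$. As $\delta$ commutes with $\ad y$ for all $y\in\frn^+(\F_p)$, the element $y_1$ centralizes $\frn^+$. Hence $y_1=xy_0$ with $x\in E$.
\end{proof}

\begin{Proposition}\label{prop:rigid}
Let $S$ be a finite simple group of Lie type, whose type has dimension at most $d$. If the type is not a Suzuki--Ree type, assume also that its dimension is at most $\dim\bG$. Let $\rho\colon H\to\Aut(S)$ be injective. Then there are a finite extension $E/\F_p$ and an isomorphism $S\simeq\bG(E)^+$ under which $\rho$ becomes the inclusion $H\subset\bG(E)^+$.
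\end{Proposition}

\begin{proof}
Since $H$ is perfect and $\Aut(S)/S$ is solvable, $\rho(H)\subset S$. The adjoint representation is a faithful representation of $S$ of degree at most $d$ in the defining characteristic of $S$. If this characteristic were not $p$, then $\rho(u(1))$ would have an eigenvalue $\zeta$ of order $p$. For $b\in\F_p^\times$, the element $u(1)$ is conjugate in $H$ to $u(1)^{b^2}$, so every $\zeta^{b^2}$ would be an eigenvalue. This is impossible for $p>2d+1$. Thus the defining characteristic is $p$. In particular the type is not a Suzuki--Ree type, and $S=\bG'(E)^+$ for an adjoint, absolutely simple group $\bG'$ over a finite field $E\supset\F_p$, with $\dim\bG'\le\dim\bG$.

Let $\frg'$ be the Lie algebra of $\bG'$. By (G3), the action of $\widetilde{\bG}(\F_p)$ on $\frg'_k$ through $\rho$ extends to a representation $\phi\colon\widetilde{\bG}_k\to\GL(\frg'_k)$. This is a direct sum of simple modules with highest weights $\sum\lambda_i\omega_i$, where $0\le\lambda_i<p$. Under the copy of $\SL_2$ belonging to the $i$-th simple root, a highest weight vector generates a module of dimension at least $\lambda_i+1$. Hence $\lambda_i<d$. It follows that the heights of the differences of two weights in one summand are bounded by a constant $B$ depending only on $d$.

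Identify $U^\pm$ with their lifts to $\widetilde{\bG}$, and consider the polynomial maps $y\mapsto\phi(\exp(\ad y))$ on $\frn^\pm_k$. They are equivariant for the maximal torus. A monomial of degree $n$ in the root coordinates has a weight whose height is at least $n$ in absolute value, so these maps have degree at most $B$. On $\frn^\pm(\F_p)$ their values preserve the bracket of $\frg'$ and are defined over $E$. We may assume $p>2B$, and a polynomial of degree less than $p$ is recovered by interpolation from its values at the $\F_p$-points. Therefore the two maps are defined over $E$ and take all their values in $\Aut(\frg'_k)$. Since $U^+$ and $U^-$ generate $\widetilde{\bG}_k$, the image of $\phi$ lies in $\bG'_k$.

Let $\psi\colon\frg_k\to\frg'_k$ be the differential of $\phi\colon\widetilde{\bG}_k\to\bG'_k$. It is nonzero, because some summand of $\phi$ has some $\lambda_i$ with $0<\lambda_i<p$. Since $\frg_k$ is simple and $\dim\frg'\le\dim\frg$, it is an isomorphism. It is defined over $E$, as its restrictions to $\frn^\pm$ are. Finally $\phi(g)=\psi\Ad(g)\psi^{-1}$ for all $g$. So conjugation by $\psi$ is an isomorphism $\bG_E\to\bG'$ that restricts to $\rho$ on $H$.
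\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Undecidability for finite fields with two automorphisms}\label{sec:fields}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we show that Proposition~\ref{prop:one} fails as soon as there is a second automorphism. One automorphism does all the encoding. The other only certifies that the values of the variables lie in a field of degree prime to $p$.

\begin{Theorem}\label{thm:two}
Let $p$ be any prime. No algorithm decides whether a system with two automorphisms has a solution in some finite field of characteristic $p$.
\end{Theorem}

\begin{Proposition}\label{prop:encode}
From a Diophantine system $D$ one can compute a system $\Sigma_1(D)$, with one automorphism $\sigma$ and a distinguished variable $c$, having the following properties.
\begin{enumerate}
\item If $\Sigma_1(D)$ has a solution in a finite field $E$, and $[E:E^\sigma]$ is prime to $\Char E$, then $D$ is solvable.
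\item Suppose $D$ has a solution with all entries less than $m$, where $m\ge2$, and let $q\equiv1\bmod m^2$ be a prime power. Then $\Sigma_1(D)$ has a solution in $\F_{q^m}$ in which $\sigma$ is the $q$-th power map and $c$ has multiplicative order $m^2$.
\end{enumerate}
\end{Proposition}

For the next two lemmas, let $\sigma$ be an automorphism of a finite field $E$, put $F=E^\sigma$, and assume that $[E:F]$ is prime to $\Char E$. Then
\[
  \pi=[E:F]^{-1}\Tr_{E/F}
\]
is an $F$-linear projection onto $F$. Its kernel is $(\sigma-1)E$, by the additive form of Hilbert's Theorem 90. Call $v\in E^\times$ an \defi{eigenvector} if $\lambda(v):=\sigma(v)/v$ lies in $F$. The eigenvectors form a group, on which $\lambda$ is a homomorphism with kernel $F^\times$. Since $\pi(v)=\pi(\sigma v)=\lambda(v)\pi(v)$, an eigenvector satisfies
\begin{equation}\label{eq:pi}
  \pi(v)=\begin{cases}v&\text{if }\lambda(v)=1,\\0&\text{otherwise.}\end{cases}
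\end{equation}
Let $\Int(z,v)$ be the condition
\begin{equation}\label{eq:int}
  v\text{ is an eigenvector, and }\ 1-v=v(1-z)(\sigma(y)-y)\ \text{ for some }y\in E.
\end{equation}

\begin{Lemma}\label{lem:interval}
Let $z$ be an eigenvector such that $\lambda(z)$ has order $m\ge2$. Then $\Int(z,v)$ holds if and only if $v\in\{1,z,\dots,z^{m-1}\}$.
\end{Lemma}

\begin{proof}
Put $\theta=\lambda(z)$ and $\gamma=z^m$. Then $\gamma\in F$ and $z\notin F$. The field $F$ contains the primitive $m$-th root of unity $\theta$, and hence all $m$-th roots of unity, so $\gamma\ne1$. Thus
\[
  \frac1{1-z}=\frac{1+z+\dots+z^{m-1}}{1-\gamma}.
\]
For an eigenvector $v$, the condition $\Int(z,v)$ says that $\pi$ kills $(v^{-1}-1)/(1-z)$. Equivalently,
\begin{equation}\label{eq:sum}
  \sum_{j=0}^{m-1}\pi(z^j/v)=\sum_{j=0}^{m-1}\pi(z^j).
\end{equation}
By~\eqref{eq:pi} the right side is $1$. If $\lambda(v)$ is not a power of $\theta$, the left side is $0$. Otherwise $\lambda(v)=\theta^j$ for exactly one $j$ with $0\le j<m$, and the left side is $z^j/v$. So~\eqref{eq:sum} holds exactly when $v=z^j$ for some $j$ in this range.
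\end{proof}

Let $\Pow_z(b,v,e)$ be the condition
\[
  b\in F^\times,\qquad e\in F^\times,\qquad \Int(z,v),\qquad \Int(bz,ev).
\]

\begin{Lemma}\label{lem:power}
With $z$ and $m$ as in Lemma~\ref{lem:interval}, $\Pow_z(b,v,e)$ holds if and only if $b\in F^\times$ and there is an integer $j$ with $0\le j<m$, $v=z^j$ and $e=b^j$. This $j$ is determined by $v$.
\end{Lemma}

\begin{proof}
For $b\in F^\times$ we have $\lambda(bz)=\lambda(z)$, so Lemma~\ref{lem:interval} applies to $bz$ with the same $m$. This shows that the stated conditions are sufficient. Conversely, $\Pow_z(b,v,e)$ gives $v=z^j$ and $ev=(bz)^{j'}$ with $0\le j,j'<m$. Applying $\lambda$ yields $\lambda(z)^j=\lambda(v)=\lambda(z)^{j'}$. Hence $j$ is determined by $v$, we have $j'=j$, and $e=b^j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:encode}]
Membership in $F$ is the equation $\sigma(x)=x$. So being an eigenvector, $\Int$ and $\Pow$ can all be expressed by systems with one automorphism, using auxiliary variables. Let $n_1,\dots,n_s$ be the unknowns of $D$. Apart from auxiliary variables, $\Sigma_1(D)$ has variables $z,\theta,c$ and $v_i,e_i$ for $0\le i\le s$. It consists of the following conditions:
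\begin{enumerate}
\item[(a)] $z\ne0$, \ $\sigma(z)=\theta z$, \ $\sigma(\theta)=\theta$ \ and \ $\theta\ne1$;
\item[(b)] $\Pow_z(c,v_i,e_i)$ for $0\le i\le s$;
\item[(c)] $\sigma(v_0)\sigma(z)=v_0z$ \ and \ $e_0c=\theta$;
\item[(d)] $e_i=c$ for each equation $n_i=1$ of $D$;
\item[(e)] $e_ie_j=e_l$ for each equation $n_i+n_j=n_l$ of $D$;
\item[(f)] $\Pow_z(e_i,v_j,e_l)$ for each equation $n_in_j=n_l$ of $D$.
\end{enumerate}

Take a solution as in (1). By (a), $z$ is an eigenvector and $\theta=\lambda(z)$ has some order $m\ge2$. By (b) and Lemma~\ref{lem:power}, there are integers $0\le n_i<m$ with $v_i=z^{n_i}$ and $e_i=c^{n_i}$ for $0\le i\le s$. The first equation in (c) says that $\theta^{n_0+1}=1$, so $n_0=m-1$. The second then says that $c^m=\theta$. If $M$ is the order of $c$, this gives $M/\gcd(M,m)=m$. Hence $m$ divides $M$, and $M=m^2$.

Conditions (d), (e) and (f) now read
\[
  c^{n_i}=c,\qquad c^{n_i+n_j}=c^{n_l},\qquad c^{n_in_j}=c^{n_l}.
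\]
All the exponents lie in $[0,m^2)$, so the two exponents in each equation are equal as integers. Thus $(n_1,\dots,n_s)$ is a solution of $D$.

For (2), take $F=\F_q$ and $E=\F_{q^m}$. Note that $m$ is prime to $q$. Choose $c\in\F_q^\times$ of order $m^2$ and put $\theta=c^m$. The norm of $\theta$ from $E$ to $F$ is $\theta^m=1$, so by Hilbert's Theorem 90 there is $z\in E^\times$ with $\sigma(z)=\theta z$. Given the solution $(n_1,\dots,n_s)$ of $D$, put $n_0=m-1$, $v_i=z^{n_i}$ and $e_i=c^{n_i}$. Then (a)--(f) hold, by Lemma~\ref{lem:power}.
\end{proof}

Now fix $p$. Let $\Sigma_2(D)$ be the system with two automorphisms $\sigma_1=\sigma$ and $\sigma_2=\tau$ obtained from $\Sigma_1(D)$ as follows. Add the equation $\tau(x)=x$ for every variable $x$ of $\Sigma_1(D)$, including the auxiliary ones. Then add one more variable $\xi$ and the equations
\[
  \xi^p-\xi=1,\qquad \tau(\xi)=\xi+1.
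\]

\begin{Corollary}\label{cor:encode}
If $\Sigma_2(D)$ has a solution in a finite field of characteristic $p$, then $D$ is solvable. If $D$ is solvable, then $\Sigma_2(D)$ has solutions in fields $\F_{p^{pn}}$, with $n$ prime to $6$, in which $c$ has arbitrarily large order.
\end{Corollary}

\begin{proof}
Take a solution in a finite field $E'$ of characteristic $p$, and let $E=(E')^\tau$. The element $\xi$ generates $\F_{p^p}$ and does not lie in $E$, so $[E:\F_p]$ is prime to $p$. The field $E$ is stable under $\sigma$ and contains the values of all variables of $\Sigma_1(D)$. Hence $D$ is solvable by Proposition~\ref{prop:encode}(1).

Conversely, suppose $D$ is solvable. Pick $f\in\{5,7\}$ with $f\ne p$, and a prime $\ell$ dividing $(p^f-1)/(p-1)$. Then $\ell\ne p$ and the order of $p$ modulo $\ell$ divides $f$. Moreover $\ell=f$ or $\ell\equiv1\bmod f$, so $\ell\ge5$. Let $m$ be any sufficiently large power of $\ell$, and let $q$ be the least power of $p$ with $q>1$ and $q\equiv1\bmod m^2$. The degree $n$ of $E=\F_{q^m}$ over $\F_p$ has no prime factors other than $f$ and $\ell$, so it is prime to $6p$. Proposition~\ref{prop:encode}(2) gives a solution of $\Sigma_1(D)$ in $E$ with $c$ of order $m^2$. Adjoining a root $\xi$ of $x^p-x-1$ gives an extension $E'/E$ of degree $p$. Extend $\sigma$ to $E'$, and let $\tau$ be the automorphism of $E'/E$ with $\tau(\xi)=\xi+1$.
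\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
By Corollary~\ref{cor:encode}, such an algorithm applied to $\Sigma_2(D)$ would decide whether $D$ is solvable.
\end{proof}

\begin{Remarks}\hfill
\begin{enumerate}
\item The proof shows that one automorphism already gives undecidability if we admit only fields of degree prime to $p$ over $\F_p$, for example the fields $\F_{2^n}$ with $n$ odd.
\item This is consistent with Proposition~\ref{prop:one}. Every element of $E$ has the form $\sigma(y)-y$ in a suitable extension of $E$, so without a restriction on the degree the equation in~\eqref{eq:int} imposes no condition on $v$.
\end{enumerate}
\end{Remarks}

\subsection{Equations involving the trace}
The second automorphism can be exchanged for the trace map.

\begin{Theorem}\label{thm:trace}
Let $p$ be any prime. No algorithm decides whether a finite set of polynomial equations in $x_i$, $x_i^q$ and $\Tr_{\F_{q^n}/\F_q}(x_i)$ has a solution in $\F_{q^n}$ for some power $q$ of $p$ and some $n\ge1$.
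\end{Theorem}

\begin{proof}
In $\Sigma_1(D)$ read $\sigma(x)$ as $x^q$, and add the condition $\Tr_{\F_{q^n}/\F_q}(1)\ne0$, which says that $n$ is prime to $p$. By Proposition~\ref{prop:encode}, the resulting equations have a solution for some $q$ and $n$ if and only if $D$ is solvable.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Bounded rank does not make the image problem decidable}\label{sec:groups}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we turn the systems $\Sigma_2(D)$ into group presentations. Let $\calX$ be a finite set of Lie types, at least one of which is not a Suzuki--Ree type. For instance, $\calX$ may be $\{A_1\}$, or the set of all types of rank at most $r$. Let $\calC(\calX)$ be the class of finite almost simple groups whose socle has type in $\calX$, in any characteristic.

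\begin{Theorem}\label{thm:images}
No algorithm decides whether a finitely presented group maps onto a member of $\calC(\calX)$, and none decides whether it maps onto infinitely many nonisomorphic members. This remains true for groups with abelianization $\Z^2$.
\end{Theorem}

\begin{Theorem}\label{thm:universal}
The set of universal sentences in the language of groups that hold in every member of $\calC(\calX)$ is undecidable.
\end{Theorem}

Our groups contain a fixed finite simple group $H$, and become abelian when $H$ is killed. A nonabelian image therefore contains a copy of $H$. By Proposition~\ref{prop:rigid} this copy fixes the characteristic and a system of coordinates, in which the other generators have to be root elements and field automorphisms. Section~\ref{subsec:presentation} gives the presentation, and Section~\ref{subsec:homs} compares its homomorphisms with the solutions of $\Sigma_2(D)$.

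\subsection{The group attached to a Diophantine system}\label{subsec:presentation}

Let $d$ be the largest dimension of a type in $\calX$. Among the types in $\calX$ that are not Suzuki--Ree types, choose one, $X$, of largest dimension. Fix a prime $p\ge7$ that is large enough for Section~\ref{subsec:lie}, and let $\bG$ be the adjoint group over $\F_p$ for which $H=\bG(\F_p)^+$ has type $X$. A twist has order at most $3$, so $\bG(E)^+$ has type $X$ whenever $[E:\F_p]$ is prime to $6$. These choices depend only on $\calX$. Let $u(x)$, $t$ and $w$ be as in~\eqref{eq:utw}.

Given a Diophantine system $D$, write $\Sigma_2(D)$ in the normal form~\eqref{eq:normal}, and call the conditions of the fourth kind \defi{product conditions}. The group $\Gamma_D$ is generated by the elements of $H$, two symbols $s_1,s_2$, a symbol $a_x$ for each variable $x$, and two symbols $b_\mu,b'_\mu$ for each product condition $\mu$. We call the symbols $a_x$, $b_\mu$ and $b'_\mu$ the \defi{root generators}. The relations are the multiplication table of $H$ together with the following:
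\begin{enumerate}
\item[(R1)] $s_1$ and $s_2$ commute with each other and with $H$;
\item[(R2)] each root generator $a$ commutes with $U^+(\F_p)$ and satisfies $a^p=1$ and $tat^{-1}=a^4$;
\item[(R3)] $a_x=u(1)$, \ $a_xa_y=a_z$ \ or \ $s_ia_xs_i^{-1}=a_y$, \ for each condition $x=1$, $x+y=z$ or $\sigma_i(x)=y$, respectively;
\item[(R4)] for each product condition $\mu$, with equation $xy=z$,
\[
  g_\mu\,u(1)\,g_\mu^{-1}=a_x\quad\text{and}\quad g_\mu\,a_y\,g_\mu^{-1}=a_z,
  \qquad\text{where } g_\mu:=b_\mu\,(wb'_\mu w^{-1})\,b_\mu\,w^{-1}.
\]
\end{enumerate}
This is a finite presentation, and it can be computed from $D$.

\begin{Lemma}\label{lem:ab}
The quotient of $\Gamma_D$ by the normal closure of $H$ is free abelian on $s_1,s_2$, and it is the abelianization of $\Gamma_D$. The root generators are trivial in it.
\end{Lemma}

\begin{proof}
Once $t=1$, the relations (R2) give $a^3=a^p=1$, so $a=1$ for every root generator $a$. The only relation that remains is $s_1s_2=s_2s_1$. Since $H$ is perfect, this quotient is the abelianization.
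\end{proof}

\subsection{Homomorphisms and solutions}\label{subsec:homs}

\begin{Proposition}\label{prop:sound}
Let $S$ be a finite simple group whose type lies in $\calX$. If some homomorphism $\rho\colon\Gamma_D\to\Aut(S)$ is nontrivial on $H$, then $D$ is solvable.
\end{Proposition}

\begin{proof}
As $H$ is simple, $\rho$ is injective on $H$. By Proposition~\ref{prop:rigid} and (G2), we may assume that $S=\bG(E)^+$, that $\Aut(S)=\Aut(\frg_E)\rtimes\Gal(E/\F_p)$, and that $\rho$ restricts to the inclusion on $H$. By (R1) and Lemma~\ref{lem:centralizers}(1), the elements $\sigma_i:=\rho(s_i)$ lie in $\Gal(E/\F_p)$.

Let $a$ be a root generator. Since $\Gal(E/\F_p)$ is abelian, Lemma~\ref{lem:ab} shows that $\rho(a)\in\Aut(\frg_E)$. By (R2) and Lemma~\ref{lem:centralizers}(2), $\rho(a)\in u(E)$. So we may assign to each variable $x$ the element $\bar x\in E$ with $\rho(a_x)=u(\bar x)$. The map $u$ is an injective homomorphism defined over $\F_p$. Hence (R3) shows that these values satisfy the conditions of the first three kinds in~\eqref{eq:normal}.

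Let $\mu$ be a product condition, with equation $xy=z$. Then $\rho(g_\mu)=\iota(g)$ for some $g\in\SL_2(E)$. By the first relation in (R4), $g$ conjugates a nontrivial upper triangular unipotent matrix to an upper triangular matrix. So $g$ is upper triangular, say with diagonal entries $\beta,\beta^{-1}$, and conjugation by $\iota(g)$ sends $u(\alpha)$ to $u(\beta^2\alpha)$ for all $\alpha\in E$. The two relations in (R4) now give $\bar x=\beta^2$ and $\bar z=\beta^2\bar y$, so $\mu$ holds. We have found a solution of $\Sigma_2(D)$ in $E$, and Corollary~\ref{cor:encode} shows that $D$ is solvable.
\end{proof}

\begin{Proposition}\label{prop:complete}
If $D$ is solvable, then $\Gamma_D$ maps onto arbitrarily large almost simple groups with socle of type $X$, by homomorphisms that are injective on $H$.
\end{Proposition}

\begin{proof}
By Corollary~\ref{cor:encode} and Lemma~\ref{lem:normal}, the normal form of $\Sigma_2(D)$ has a solution $x\mapsto\bar x$, with automorphisms $\sigma_1,\sigma_2$, in a finite field $E$ whose degree over $\F_p$ is prime to $6$. We may take the order of $\bar c$ as large as we like. Send $H$ to itself, $s_i$ to $\sigma_i$ and $a_x$ to $u(\bar x)$. For a product condition $\mu$ with equation $xy=z$, write $\bar x=\beta^2$ and send $b_\mu$ to $u(\beta)$ and $b'_\mu$ to $u(\beta^{-1})$. Then $g_\mu$ is sent to the image under $\iota$ of
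\[
  \begin{pmatrix}1&\beta\\0&1\end{pmatrix}
  \begin{pmatrix}1&0\\-\beta^{-1}&1\end{pmatrix}
  \begin{pmatrix}1&\beta\\0&1\end{pmatrix}
  \begin{pmatrix}0&-1\\1&0\end{pmatrix}
  =\begin{pmatrix}\beta&0\\0&\beta^{-1}\end{pmatrix},
\]
so (R4) holds. Relations (R1) and (R3) are immediate. Relations (R2) hold because the highest root group is central in $U^+$ and $t\,u(\alpha)\,t^{-1}=u(4\alpha)$. We obtain a homomorphism
\[
  \rho\colon\Gamma_D\to\bG(E)\rtimes\Gal(E/\F_p).
\]

The group $L=\rho(\Gamma_D)\cap\bG(E)$ is normal in $\rho(\Gamma_D)$ and contains $H$. By (G4) there is a subfield $E_1\subset E$ with $S:=\bG(E_1)^+\subset L\subset\bG(E_1)$. The simple group $S$ has type $X$, since $[E_1:\F_p]$ is prime to $6$. It is the derived group of $L$, so it is normal in $\rho(\Gamma_D)$. Conjugation gives a homomorphism $\Gamma_D\to\Aut(S)$ which is injective on $H$ and whose image contains all inner automorphisms. This image is almost simple with socle $S$. Finally, $u(\bar c)\in L\subset\bG(E_1)$ implies $\bar c\in E_1$. So $\#S\ge\#E_1$ exceeds the order of $\bar c$.
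\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:images}]
The group $\Gamma_D$ has abelianization $\Z^2$ by Lemma~\ref{lem:ab}. If $D$ is solvable, then $\Gamma_D$ maps onto infinitely many nonisomorphic members of $\calC(\calX)$, by Proposition~\ref{prop:complete}. If $D$ is not solvable, then every homomorphism from $\Gamma_D$ to a member of $\calC(\calX)$ kills $H$, by Proposition~\ref{prop:sound}. Its image is then abelian by Lemma~\ref{lem:ab}, so it is not surjective. Either algorithm would therefore decide whether $D$ is solvable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Regard the generators of $\Gamma_D$ as variables, and consider the universal sentence stating that the relations of $\Gamma_D$ imply that the generator $u(1)$ is trivial. By Propositions~\ref{prop:sound} and~\ref{prop:complete}, this sentence holds in every member of $\calC(\calX)$ if and only if $D$ is not solvable.
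\end{proof}

\begin{Remarks}\hfill
\begin{enumerate}
\item Among finitely presented groups that have an image in $\calC(\calX)$, the order of the smallest such image is not bounded by any computable function of the length of the presentation. Such a bound would solve the image problem.

\item Two cyclic factors in the abelianization are needed for a construction of this kind. Suppose $\Gamma$ has abelianization $\Z$. A homomorphism from $\Gamma$ to $\PGL_2(E)\rtimes\Aut(E)$ involves only the powers of one field automorphism. So by Proposition~\ref{prop:one} it is decidable whether a given element of $\Gamma$ survives under such a homomorphism for some finite field $E$.

\item Our argument chooses $p$ large, so it does not treat sets $\calX$ that consist only of Suzuki--Ree types. The results of Section~\ref{sec:fields} hold for $p=2$ and $p=3$. What is missing is a substitute for the group theory of Section~\ref{subsec:lie} in these characteristics.
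\end{enumerate}
\end{Remarks}

\begin{thebibliography}{BELS19}

\bibitem[Ax68]{Ax68}
J.~Ax, \emph{The elementary theory of finite fields}, Ann. of Math. (2) \textbf{88} (1968), 239--271.

\bibitem[BELS19]{BELS19}
M.~R. Bridson, D.~M. Evans, M.~W. Liebeck and D.~Segal, \emph{Algorithms determining finite simple images of finitely presented groups}, Invent. Math. \textbf{218} (2019), 623--648.

\bibitem[BW15]{BW15}
M.~R. Bridson and H.~Wilton, \emph{The triviality problem for profinite completions}, Invent. Math. \textbf{202} (2015), 839--874.

\bibitem[BGL77]{BGL77}
N.~Burgoyne, R.~Griess and R.~Lyons, \emph{Maximal subgroups and automorphisms of Chevalley groups}, Pacific J. Math. \textbf{71} (1977), 365--403.

\bibitem[CH99]{CH99}
Z.~Chatzidakis and E.~Hrushovski, \emph{Model theory of difference fields}, Trans. Amer. Math. Soc. \textbf{351} (1999), 2997--3071.

\bibitem[GLS98]{GLS98}
D.~Gorenstein, R.~Lyons and R.~Solomon, \emph{The classification of the finite simple groups, Number 3}, Math. Surveys Monogr. \textbf{40.3}, Amer. Math. Soc., 1998.

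\bibitem[Gur99]{Gur99}
R.~M. Guralnick, \emph{Small representations are completely reducible}, J. Algebra \textbf{220} (1999), 531--541.

\bibitem[Hru04]{Hru04}
E.~Hrushovski, \emph{The elementary theory of the Frobenius automorphisms}, arXiv:math/0406514.

\bibitem[Jam15]{Jam15}
S.~Jambor, \emph{An $L_2$-quotient algorithm for finitely presented groups on arbitrarily many generators}, J. Algebra \textbf{423} (2015), 1109--1142.

\bibitem[Mac97]{Mac97}
A.~Macintyre, \emph{Generic automorphisms of fields}, Ann. Pure Appl. Logic \textbf{88} (1997), 165--180.

\bibitem[Mal61]{Mal61}
A.~I. Mal'cev, \emph{Elementary properties of linear groups} (1961), translated in: The metamathematics of algebraic systems, North-Holland, 1971.

\bibitem[Mat70]{Mat70}
Yu.~V. Matiyasevich, \emph{The Diophantineness of enumerable sets}, Dokl. Akad. Nauk SSSR \textbf{191} (1970), 279--282.

\bibitem[Phe91]{Phe91}
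T.~Pheidas, \emph{Hilbert's tenth problem for fields of rational functions over finite fields}, Invent. Math. \textbf{103} (1991), 1--8.

\bibitem[PF09]{PF09}
W.~Plesken and A.~Fabia\'nska, \emph{An $L_2$-quotient algorithm for finitely presented groups}, J. Algebra \textbf{322} (2009), 914--935.

\bibitem[PSW20]{PSW20}
G.~Pogudin, T.~Scanlon and M.~Wibmer, \emph{Solving difference equations in sequences: universality and undecidability}, Forum Math. Sigma \textbf{8} (2020), e33.

\bibitem[Sel67]{Sel67}
G.~B. Seligman, \emph{Modular Lie algebras}, Ergeb. Math. Grenzgeb. \textbf{40}, Springer, 1967.

\bibitem[Slo81]{Slo81}
A.~M. Slobodskoi, \emph{Undecidability of the universal theory of finite groups}, Algebra i Logika \textbf{20} (1981), 207--230.

\bibitem[Ste61]{Ste61}
R.~Steinberg, \emph{Automorphisms of classical Lie algebras}, Pacific J. Math. \textbf{11} (1961), 1119--1129.

\bibitem[Ste63]{Ste63}
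R.~Steinberg, \emph{Representations of algebraic groups}, Nagoya Math. J. \textbf{22} (1963), 33--56.

\bibitem[Zou21]{Zou21}
T.~Zou, \emph{Pseudofinite difference fields and counting dimensions}, J. Math. Log. \textbf{21} (2021).

\end{thebibliography}

\end{document}
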